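\documentclass[a4paper,10pt,twoside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks,linkcolor=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}{Question}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sgn}{sgn}

\title[Approximation by fractional $p$-harmonic functions]{Approximating arbitrary functions by solutions of the fractional $p$-Laplace equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Dipierro, Savin and Valdinoci proved that every function is locally $s$-harmonic up to a small error. We extend this to the fractional $p$-Laplacian for all $0<s<1$ and $1<p<\infty$. The approximation is uniform and in the energy norm, and it is produced by exterior data in any prescribed open set. For derivatives there is a dichotomy: approximation in every $C^k$ norm is possible if and only if $p$ is an even integer. We also show that the fractional $p$-Laplace evolution can be steered from the exterior along any continuous path in $L^2$, up to a small error.

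\medskip
\noindent{\bf Keywords.} Fractional $p$-Laplacian, Runge approximation, concentrated exterior data, critical points, approximate controllability.

\noindent{\bf Mathematics Subject Classification (2020)}: Primary 35R11; secondary 35J92, 35A35, 93B05
\end{abstract}

\tableofcontents

\section{Introduction}

This article is concerned with the shapes that solutions of the fractional $p$-Laplace equation can take. Let $n\ge1$, $0<s<1$, $1<p<\infty$, and set
\[
Lu(x):=(-\Delta_p)^su(x)=\mathrm{P.V.}\int_{\R^n}\frac{|u(x)-u(y)|^{p-2}(u(x)-u(y))}{|x-y|^{n+sp}}\,dy .
\]
Weak solutions of $Lu=0$ are called \emph{$(s,p)$-harmonic}. Given a bounded open set $\Omega\subset\R^n$ with exterior $\Omega_e:=\R^n\setminus\overline\Omega$, we write $u_\Phi$ for the solution of
\begin{equation}\label{eq:dirichlet}
\begin{cases}Lu=0&\text{in }\Omega,\\ u=\Phi&\text{in }\R^n\setminus\Omega\end{cases}
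\end{equation}
(see Section~\ref{sec:forward}). We consider the following problem.

\begin{question}\label{q}
Can every function on $\Omega$ be approximated by $(s,p)$-harmonic functions? If so, can the exterior data be confined to a given open set $W\subset\Omega_e$, and how many derivatives can be approximated?
\end{question}

For the local $p$-Laplacian the maximum principle gives a negative answer. For $p=2$ and $s<1$ the answer is well known, and we recall it first.

\subsection{The linear approximation theorem}

Dipierro, Savin and Valdinoci \cite[Theorem~1.1]{DSV17} proved that for every $k\in\N$, $f\in C^k(\overline B_1)$ and $\eps>0$ there is a compactly supported $u\in H^s(\R^n)$ with $(-\Delta)^su=0$ in $B_1$ and $\|u-f\|_{C^k(B_1)}\le\eps$. Krylov \cite{Kry18} gave a version for other powers of the Laplacian. Ghosh, Salo and Uhlmann \cite{GSU20} obtained approximation with data in an arbitrary exterior open set, and used it to solve the fractional Calder\'on problem. There are extensions to evolution equations and to many other linear operators \cite{DSV19,CDV19}, quantitative versions \cite{RS20}, and results on approximate controllability from the exterior \cite{War19}. These arguments use that solutions form a vector space, either to add approximations of monomials or to argue by duality from unique continuation.

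\subsection{Nonlinear nonlocal equations}

For $p\ne2$ solutions cannot be added. The closest result known to us is that of Villa-Morales \cite{VM19}, who showed that the \emph{linear span} of the $(s,p)$-harmonic functions is dense in $C^k(\overline B_1)$. Elements of this span are in general not solutions. Unique continuation for $L$ was recently studied by Grube \cite{Gru26}, but there is no duality that turns it into approximation. To the best of our knowledge, Question~\ref{q} has been open for every $p\neq2$.

Our starting point is an idea of Kar, Lin and Zimmermann \cite{KLZ22}, who adapted the concentrating boundary data of Kohn and Vogelius \cite{KV84} to an inverse problem for a weighted version of $L$. They take bumps $\Phi_N$ of width $1/N$ and unit energy at an exterior point and prove that $u_{\Phi_N}-\Phi_N\to0$. The proof combines the monotonicity of $L$ with the fact that the bump acts on $\Omega$ only through a nonsingular integral. At their amplitude $N^{n/p-s}$ this integral tends to zero.

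We use the same scheme at the larger amplitude $N^{n/(p-1)}$. Then the integral converges to a multiple of $|x-y_0|^{-n-sp}$, where $y_0$ is the point of concentration, \emph{whatever bounded values the function takes in $\Omega$}. Several bumps therefore act additively, although the equation is nonlinear, and they can imitate any source term. Their energy tends to infinity, so we need a stability estimate that does not depend on it.

\subsection{Main results}

The first theorem is a Runge approximation property for the whole range of $s$ and $p$.

\begin{theorem}[Runge approximation]\label{thm:runge}
Let $\Omega\subset\R^n$ be a bounded open set, $W\subset\Omega_e$ a nonempty open set, $0<s<1$ and $1<p<\infty$. For all $f\in C_c^\infty(\R^n)$ and $\eps>0$ there is $g\in C_c^\infty(W)$ such that
\[
\|u_{f+g}-(f+g)\|_{W^{s,p}(\R^n)}+\|u_{f+g}-(f+g)\|_{L^\infty(\R^n)}<\eps .
\]
\end{theorem}

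For derivatives we have a positive and a negative result.

\begin{theorem}[Approximation of derivatives]\label{thm:smooth}
Let $\Omega\subset\R^n$ be a bounded open set, $0<s<1$ and $\ell\in\N$. Assume that $p\in\{4,6,8,\dots\}$, or that $p>n+6$ and $\ell<p-3-n/2$. For all $f\in C^\ell(\R^n)$ and $\eps>0$ there is $u\in C_c^\ell(\R^n)$ which is $(s,p)$-harmonic in a neighborhood of $\overline\Omega$ and satisfies $\|u-f\|_{C^\ell(\overline\Omega)}<\eps$.
\end{theorem}

\begin{theorem}[Obstruction at critical points]\label{thm:obstruction}
Let $0<s<1$, and assume that $1<p<\infty$ is not an even integer. Let $u$ be $(s,p)$-harmonic in an open set $\Omega\subset\R^n$ and of class $C^k$ there, where $k\in\N$.
\begin{enumerate}[(i)]
\item If $n\ge2$, $k\ge2$ and $k>2p-2-sp$, then $u$ has no critical point in $\Omega$ at which its Hessian is invertible and indefinite.
\item If $n=1$ and $k\ge p+3$, then $u$ does not take the same value at a critical point and at a noncritical point of $\Omega$.
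\end{enumerate}
\end{theorem}

These theorems have the following consequences.

\begin{proposition}[Density of solutions]\label{prop:density}
Let $\Omega,W,s,p$ be as in Theorem~\ref{thm:runge}.
\begin{enumerate}[(i)]
\item The set $\{u_g-g: g\in C_c^\infty(W)\}$ is dense in $\widetilde W^{s,p}(\Omega)$.
\item Every $f\in C(\overline\Omega)$ is a uniform limit on $\overline\Omega$ of compactly supported functions that are $(s,p)$-harmonic in a neighborhood of $\overline\Omega$.
\end{enumerate}
\end{proposition}

\begin{proposition}[Dichotomy]\label{prop:dichotomy}
Let $n\ge1$, $0<s<1$ and $1<p<\infty$. The functions that are $(s,p)$-harmonic in $B_1$ and belong to $C^k(\overline B_1)$ are dense in $C^k(\overline B_1)$ for every $k\in\N$ if and only if $p$ is an even integer.
\end{proposition}

\begin{proposition}[Approximate controllability along a path]\label{prop:control}
Let $\Omega,W,s,p$ be as in Theorem~\ref{thm:runge}, and let $T,\eps>0$ and $f\in C([0,T];L^2(\Omega))$. There is $g\in C_c^\infty((0,T)\times W)$ such that the solution of
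\begin{equation}\label{eq:parabolic}
\begin{cases}\p_tu+Lu=0&\text{in }(0,T)\times\Omega,\\ u=g&\text{in }(0,T)\times(\R^n\setminus\Omega),\\ u(0)=f(0)&\text{in }\Omega\end{cases}
\end{equation}
satisfies $\|u(t)-f(t)\|_{L^2(\Omega)}<\eps$ for all $t\in[0,T]$.
\end{proposition}

When $p$ is not an even integer, we do not determine the exact order at which density stops. For example, if $n\ge2$, $p\ne2$ and $p<4/(2-s)$, then density holds in $C^0$ and fails in $C^2$, and we leave the case of $C^1$ open.

\subsection{Organization of the article}

Section~\ref{sec:prelim} fixes the notation, and Section~\ref{sec:forward} contains the stability estimate. Theorems~\ref{thm:runge}, \ref{thm:smooth} and \ref{thm:obstruction} are proved in Sections~\ref{sec:runge}, \ref{sec:smooth} and \ref{sec:obstruction}, respectively. The three propositions are derived in Section~\ref{sec:consequences}.

\section{Preliminaries}\label{sec:prelim}

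We use the notation
\[
J(t):=|t|^{p-2}t,\qquad K(z):=|z|^{-n-sp},\qquad \delta v(x,y):=v(x)-v(y),
\]
together with $d\nu:=K(x-y)\,dxdy$ and $p':=p/(p-1)$.

\subsection{Function spaces}

The space $W^{s,p}(\R^n)$ consists of all $v\in L^p(\R^n)$ with $[v]^p:=\int_{\R^{2n}}|\delta v|^p\,d\nu<\infty$. The closure of $C_c^\infty(\Omega)$ in it is denoted by $V:=\widetilde W^{s,p}(\Omega)$. It is stable under composition with Lipschitz functions vanishing at $0$. Since $\Omega$ is bounded, the fractional Sobolev inequality \cite{DPV12} gives some $q>p$ with
\begin{equation}\label{eq:sobolev}
\|\varphi\|_{L^p}+\|\varphi\|_{L^q}\le C[\varphi]\quad\text{for all }\varphi\in V.
\end{equation}
We measure the size of a functional $R\in V^*$ by
\[
\|R\|_*:=\sup_{0\ne\varphi\in V}\frac{|\langle R,\varphi\rangle|}{|\{\varphi\ne0\}|^{1/p'}\,[\varphi]}\in[0,\infty].
\]
By H\"older's inequality and \eqref{eq:sobolev}, $\|R\|_*\le C\|R\|_{L^\infty(\Omega)}$ if $R$ is a bounded function.

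\subsection{Nonlocal operators}

The weak form of $L$ is
\[
\langle Lu,\varphi\rangle:=\frac12\int_{\R^{2n}}J(\delta u)\,\delta\varphi\,d\nu .
\]
It defines a continuous monotone map from $W^{s,p}(\R^n)$ to its dual.

\begin{definition}
A function $u\in W^{s,p}_{\rm loc}(\Omega)$ with $\int_{\R^n}|u|^{p-1}(1+|y|)^{-n-sp}\,dy<\infty$ is $(s,p)$-harmonic in $\Omega$ if $\langle Lu,\varphi\rangle=0$ for all $\varphi\in C_c^\infty(\Omega)$.
\end{definition}

Such functions are continuous in $\Omega$ \cite{DKP16}. The class is invariant under translations, dilations, and the addition of and multiplication by constants.

Suppose that two bounded functions $v,\tilde v\in W^{s,p}(\R^n)$ agree outside a set $E$ at positive distance from $\Omega$. For $\varphi\in V$, the integrands defining $\langle L\tilde v,\varphi\rangle$ and $\langle Lv,\varphi\rangle$ differ only on $\Omega\times E$ and $E\times\Omega$. Hence, as an element of $V^*$, the difference $L\tilde v-Lv$ is the function
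\begin{equation}\label{eq:separated}
x\mapsto\int_E\big(J(v(x)-\tilde v(y))-J(v(x)-v(y))\big)K(x-y)\,dy .
\end{equation}

\subsection*{Conventions}
$B_r$ is the open ball of radius $r$ about the origin. Constants may always depend on $n,s,p$. After shrinking $W$, we assume that it is a ball with $\overline W\subset\Omega_e$.

\section{The forward problem and stability}\label{sec:forward}

\subsection{Auxiliary lemma}

\begin{lemma}\label{lem:aux}
For $\lambda,\Lambda>0$ there are constants $C_\lambda,C_\Lambda\ge1$ such that
\begin{align}
|b|^p&\le\lambda^p|a|^p+C_\lambda\big(J(a+b)-J(a)\big)b&&\text{for }a,b\in\R,\label{eq:mono}\\
|J(a-b)-J(a)+J(b)|&\le C_\Lambda\big(1+|b|^{(p-2)_+}\big)&&\text{for }|a|\le\Lambda,\ b\in\R.\label{eq:additive}
\end{align}
\end{lemma}

\begin{proof}
The last term in \eqref{eq:mono} is nonnegative. By homogeneity it suffices to consider $|b|=1$ and $|a|\le1/\lambda$, and on this compact set $(J(a+b)-J(a))b$ has a positive minimum. For \eqref{eq:additive}, note that $|J(b)-J(b-a)|$ is at most $C|a|^{p-1}$ if $p\le2$, and at most $C|a|(|a|+|b|)^{p-2}$ if $p\ge2$.
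\end{proof}

\subsection{Well-posedness and stability}

For each $\Phi\in W^{s,p}(\R^n)$ there is a unique $u_\Phi\in\Phi+V$ with $\langle Lu_\Phi,\varphi\rangle=0$ for all $\varphi\in V$; see \cite[Theorem~3.4]{KLZ22}. This is the solution of \eqref{eq:dirichlet}.

In the next two statements, $f\in C_c^\infty(\R^n)$, $g\in C_c^\infty(W)$ and $\Phi=f+g$. The constants $C$ and $C_\lambda\geq1$ may depend on $\Omega$, $W$ and an upper bound for $\|f\|_{C^1}$, and only $C_\lambda$ depends on $\lambda$. \emph{Neither depends on $g$.}

\begin{lemma}[Monotonicity]\label{lem:coercive}
Let $w\in V$ and $\kappa\ge0$. Set $w_\kappa:=\sgn(w)(|w|-\kappa)_+$ and $A_\kappa:=\{|w|>\kappa\}$. Then, for $0<\lambda<1$,
\[
[w_\kappa]^p\le C\lambda^p|A_\kappa|+C_\lambda\langle L(\Phi+w)-L\Phi,w_\kappa\rangle .
\]
\end{lemma}

\begin{proof}
Let $D:=(\R^n\setminus W)^2$ and fix a ball $B$ disjoint from $\overline\Omega\cup\overline W$. For $\varphi\in V$, the pairs outside $D$ contribute at most $C\|\varphi\|_{L^p}^p$ to $[\varphi]^p$, because $W$ has positive distance from $\Omega$. Also $\|\varphi\|_{L^p}^p\le C\int_{\Omega\times B}|\delta\varphi|^p\,d\nu$. Therefore
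\[
[\varphi]^p\le C\int_D|\delta\varphi|^p\,d\nu .
\]
The number $\delta w_\kappa$ lies between $0$ and $\delta w$, so
\[
\big(J(\delta\Phi+\delta w)-J(\delta\Phi)\big)\delta w_\kappa\ge\big(J(\delta\Phi+\delta w_\kappa)-J(\delta\Phi)\big)\delta w_\kappa\ge0 .
\]
On $D$ we have $\delta\Phi=\delta f$. We apply \eqref{eq:mono} with $a=\delta f$ and $b=\delta w_\kappa$ on the part of $D$ where $\delta w_\kappa\neq0$. There $x$ or $y$ belongs to $A_\kappa$, and $\sup_x\int|\delta f|^pK(x-y)\,dy\le C$. Integration gives the claim.
\end{proof}

\begin{proposition}[Stability]\label{prop:stability}
For $0<\lambda<1$,
\[
\|u_\Phi-\Phi\|_{W^{s,p}(\R^n)}+\|u_\Phi-\Phi\|_{L^\infty(\R^n)}\le C\lambda+C_\lambda\|L\Phi\|_*^{1/(p-1)} .
\]
\end{proposition}

\begin{proof}
Let $w=u_\Phi-\Phi$. Since $\langle Lu_\Phi,w_\kappa\rangle=0$, Lemma~\ref{lem:coercive} gives
\[
[w_\kappa]^p\le C\lambda^p|A_\kappa|+C_\lambda\|L\Phi\|_*|A_\kappa|^{1/p'}[w_\kappa].
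\]
By Young's inequality, $[w_\kappa]\le M|A_\kappa|^{1/p}$ with $M=C\lambda+C_\lambda\|L\Phi\|_*^{1/(p-1)}$. The choice $\kappa=0$ yields the energy estimate. For $\kappa'>\kappa\ge0$, \eqref{eq:sobolev} implies
\[
(\kappa'-\kappa)^q|A_{\kappa'}|\le CM^q|A_\kappa|^{q/p}.
\]
As $q/p>1$, Stampacchia's iteration lemma \cite[Chapter~II, Lemma~B.1]{KS80} shows that $|A_\kappa|=0$ for $\kappa\ge CM|\Omega|^{1/p-1/q}$.
\end{proof}

\section{Runge approximation}\label{sec:runge}

By Proposition~\ref{prop:stability}, it suffices to find $g$ for which $L(f+g)$ is small in $\Omega$. The first lemma is a form of the classical antilocality of Riesz kernels. The use of the Kelvin transform in its proof goes back to Riesz \cite{Rie38}.

\begin{lemma}[Density of potentials]\label{lem:potentials}
Let $S\subset\R^n$ be compact and disjoint from $\overline W$, and let $k\ge0$ be an integer. Every $h\in C^\infty(\R^n)$ can be approximated uniformly on $S$, together with its derivatives up to order $k$, by finite sums $\sum_jc_jK(\cdot-y_j)$ with $c_j\in\R$ and $y_j\in W$.
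\end{lemma}

\begin{proof}
Let $X$ be the vector space of smooth functions on $\R^n\setminus\overline W$ that can be approximated in this way. If $F$ is smooth and $F(\cdot,y)\in X$ for all $y\in W$, then taking difference quotients shows that $\p_{y_i}F(\cdot,y)\in X$. Put $a=n+sp$. We claim that
\begin{equation}\label{eq:monomials}
(x-y)^\beta|x-y|^{-a-2|\beta|-2j}\in X\quad\text{for all }y\in W,\ j\ge0\text{ and multi-indices }\beta .
\end{equation}
For $\beta=0$ this follows from $\Delta_y|x-y|^{-b}=b(b+2-n)|x-y|^{-b-2}$, whose coefficient is nonzero for $b\ge a$. The general case follows by induction on $|\beta|$ from
\[
\p_{y_i}\frac{(x-y)^\beta}{|x-y|^{b}}=-\beta_i\frac{(x-y)^{\beta-e_i}}{|x-y|^{b}}+b\,\frac{(x-y)^{\beta+e_i}}{|x-y|^{b+2}},\qquad b=a+2|\beta|+2j .
\]
Fix $y_0\in W$ and let $z(x)=(x-y_0)/|x-y_0|^2$. By \eqref{eq:monomials}, $|x-y_0|^{-a}P(z(x))\in X$ for every polynomial $P$. Since $z$ is a diffeomorphism from $\R^n\setminus\{y_0\}$ to $\R^n\setminus\{0\}$, we can write $h(x)=|x-y_0|^{-a}H(z(x))$ with $H$ smooth near $z(S)$. It remains to approximate $H$ and its derivatives on $z(S)$ by polynomials.
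\end{proof}

\begin{lemma}[Concentrated exterior data]\label{lem:bumps}
Let $h\in C(\overline\Omega)$ and $\Lambda,\eps>0$. There is $g\in C_c^\infty(W)$ such that
\[
\|L(v+g)-Lv+h\|_{L^\infty(\Omega)}<\eps
\]
for all $v\in W^{s,p}(\R^n)$ with $|v|\le\Lambda$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:potentials} we may assume that $h=\sum_jc_jK(\cdot-y_j)$ with distinct $y_j\in W$. Choose $0\le\rho\in C_c^\infty(B_1)$ with $\int\rho^{p-1}=1$, and set
\begin{equation}\label{eq:bumps}
g_N(y):=N^{n/(p-1)}\sum_jJ^{-1}(c_j)\,\rho(N(y-y_j)).
\end{equation}
For large $N$ the summands have disjoint supports in $W$. Hence
\[
J(g_N)=\sum_jc_jN^n\rho^{p-1}(N(\cdot-y_j)),
\]
and $\int J(g_N(y))K(x-y)\,dy\to h(x)$ uniformly on $\overline\Omega$. By \eqref{eq:separated} and \eqref{eq:additive}, with $a=\delta v$ and $b=g_N(y)$, we have in $\Omega$
\begin{align*}
\Big|L(v+g_N)-Lv+\int J(g_N(y))K(\cdot-y)\,dy\Big|&\le C\int_{\supp g_N}\big(1+|g_N|^{(p-2)_+}\big)\,dy\\
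&\le CN^{-n}\big(1+N^{n(p-2)_+/(p-1)}\big).
\end{align*}
The right-hand side tends to zero and depends on $v$ only through $\Lambda$.
\end{proof}

For small $p$, the distribution $Lf$ need not be a bounded function even when $f$ is smooth. We therefore truncate the kernel.

\begin{lemma}\label{lem:truncation}
Let $f\in C_c^\infty(\R^n)$ and $r>0$. The function
\[
h_r(x):=\int_{|z|>r}J(f(x)-f(x+z))K(z)\,dz
\]
is continuous, and $\|Lf-h_r\|_*\le C\|\nabla f\|_{L^\infty}^{p-1}\,r^{(1-s)(p-1)}$.
\end{lemma}

\begin{proof}
Continuity follows by dominated convergence. Let $\varphi\in V$ and $A=\{\varphi\neq0\}$. By symmetry and H\"older's inequality,
\begin{align*}
|\langle Lf-h_r,\varphi\rangle|&=\frac12\Big|\int_{|x-y|\le r}J(\delta f)\,\delta\varphi\,d\nu\Big|\\
&\le\Big(2|A|\,\|\nabla f\|_{L^\infty}^p\int_{B_r}|z|^pK(z)\,dz\Big)^{1/p'}[\varphi].
\end{align*}
The last integral equals $Cr^{p(1-s)}$.
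\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:runge}]
Fix $\lambda$ so that the term $C\lambda$ in Proposition~\ref{prop:stability} is less than $\eps/2$. We have
\[
L(f+g)=(Lf-h_r)+\big(L(f+g)-Lf+h_r\big).
\]
The first term is small in $\|\cdot\|_*$ for small $r$, by Lemma~\ref{lem:truncation}. With $r$ fixed, Lemma~\ref{lem:bumps} provides $g$ for which the second term is small. Since $C_\lambda$ does not depend on $g$, we can achieve $C_\lambda\|L(f+g)\|_*^{1/(p-1)}<\eps/2$.
\end{proof}

\section{Approximation of derivatives}\label{sec:smooth}

The equation degenerates at critical points, so we do not use ellipticity to control derivatives. Instead, we let the exterior data create a large term of order zero, and we solve the resulting equation in $H^k(\R^n)$. That such a term yields high regularity for degenerate elliptic equations is a classical principle; see Kohn and Nirenberg \cite{KN67}.

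In this section $p$ and $\ell$ are as in Theorem~\ref{thm:smooth}. If $p$ is even, fix an integer $k\ge n+4$ with $k>\ell+n/2$. Otherwise let $k$ be the largest integer less than $p-2$; it satisfies the same two inequalities. In both cases $p\ge4$ and $J\in C^{k+1}(\R)$. For $j\le k+1$, either $J^{(j)}\equiv0$, or $j\le p-1$ and $|J^{(j)}(t)|\le C|t|^{p-1-j}$. We use the norm $\|v\|_{H^k}^2=\sum_{|\alpha|\le k}\|\p^\alpha v\|_{L^2}^2$.

\begin{lemma}\label{lem:commutator}
If $w\in\bigcap_jH^j(\R^n)$ and $|\alpha|\le k$, then
\[
\int_{\R^n}\p^\alpha(J(w))\,\p^\alpha w\,dx\ge-C\|w\|_{H^{k-1}}^p .
\]
\end{lemma}

\begin{proof}
The case $\alpha=0$ is clear. Otherwise $\p^\alpha(J(w))$ is the sum of $J'(w)\p^\alpha w$ and constant multiples of products
\[
\Pi=J^{(j)}(w)\,\p^{\beta_1}w\cdots\p^{\beta_j}w,\qquad |\beta_i|\ge1,
\]
with $j\ge2$ and $\sum|\beta_i|=|\alpha|$. Call a product of this form \emph{good} if all $|\beta_i|\le k-1$ and $\sum|\beta_i|\le k+1$. In a good product at most one factor has order greater than $(k+1)/2$. Since $(k+1)/2+n/2<k-1$, the other factors are bounded in $L^\infty$ by $C\|w\|_{H^{k-1}}$. Thus $\|\Pi\|_{L^2}\le C\|w\|_{H^{k-1}}^{p-1}$. As $J'\ge0$, this proves the lemma for $|\alpha|\le k-1$.

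Let $|\alpha|=k$. If all $|\beta_i|\le k-2$, we integrate by parts once in $\int\Pi\,\p^\alpha w$. A first derivative of $\Pi$ is a sum of good products, so this integral is bounded by $C\|w\|_{H^{k-1}}^p$. The remaining products are $J''(w)\,\p_iw\,\p^\beta w$ with $|\beta|=k-1$. Since $J''(w)^2\le CJ'(w)|w|^{p-4}$, for each $\theta>0$ we have
\[
|J''(w)\,\p_iw\,\p^\beta w\,\p^\alpha w|\le\theta J'(w)|\p^\alpha w|^2+C_\theta|w|^{p-4}|\p_iw|^2|\p^\beta w|^2 .
\]
For small $\theta$ the first term is absorbed by $J'(w)|\p^\alpha w|^2$. The integral of the second is at most $C\|w\|_{H^{k-1}}^p$, because $p\ge4$.
\end{proof}

\begin{lemma}[Resolvent estimate]\label{lem:resolvent}
For each $\Lambda_0>0$ there is $m_0$ with the following property. If $m\ge m_0$ and $\|h\|_{H^k}\le\Lambda_0$, then $v+m^{-1}Lv=h$ has a unique solution $v=\mathcal R_mh\in H^k(\R^n)$, and $\|v\|_{H^k}\le2\Lambda_0$. Moreover, $\|\mathcal R_mh_1-\mathcal R_mh_2\|_{L^2}\le\|h_1-h_2\|_{L^2}$ for any two such right-hand sides.
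\end{lemma}

\begin{proof}
Write $\delta_zv=v-v(\cdot+z)$. Then $\|\delta_zv\|_{H^{k-1}}\le C\min(1,|z|)\|v\|_{H^k}$, and in particular $H^k\subset W^{s,p}$. Uniqueness and the $L^2$ estimate follow from the monotonicity of $L$.

Let $X_N\subset L^2(\R^n)$ be the subspace of real functions with Fourier transform supported in $\overline B_N$, and let $P_N$ be the orthogonal projection onto it. The map $v\mapsto v+m^{-1}P_NLv$ is continuous and strongly monotone on $X_N$. By the Minty--Browder theorem it has a Lipschitz inverse. Let $v_\tau$ be the preimage of $\tau P_Nh$, for $0\le\tau\le1$. Then $v_0=0$, and $\tau\mapsto v_\tau$ is continuous in $H^k$, since the Sobolev norms are equivalent on $X_N$. Testing with $\sum_{|\alpha|\le k}(-1)^{|\alpha|}\p^{2\alpha}v_\tau\in X_N$ gives
\[
\|v_\tau\|_{H^k}^2+\frac1{2m}\int_{\R^n}K(z)\sum_{|\alpha|\le k}\int_{\R^n}\p^\alpha(J(\delta_zv_\tau))\,\p^\alpha\delta_zv_\tau\,dx\,dz=\tau(h,v_\tau)_{H^k}.
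\]
Since $\min(1,|z|)^pK(z)$ is integrable, Lemma~\ref{lem:commutator} implies
\[
\|v_\tau\|_{H^k}\le\Lambda_0+Cm^{-1}\|v_\tau\|_{H^k}^{p-1},
\]
with $C$ independent of $N$. If $Cm^{-1}(2\Lambda_0)^{p-1}<\Lambda_0$, the norm $\|v_\tau\|_{H^k}$ never equals $2\Lambda_0$, and so $\|v_1\|_{H^k}<2\Lambda_0$.

As $N\to\infty$, a subsequence of these solutions converges weakly in $H^k$ and locally uniformly, and it is bounded in $C^1$. For $\varphi\in C_c^\infty(\R^n)$ we have $P_N\varphi\to\varphi$ in $W^{s,p}$. By dominated convergence, the limit solves the equation.
\end{proof}

For $g\in C_c^\infty(\R^n\setminus\overline B_4)$ and $x\in\overline B_2$, define
\[
G_g(x,t):=\int_{\R^n}\big(J(t-g(y))-J(t)\big)K(x-y)\,dy .
\]
If $g_1$ and $g_2$ have disjoint supports, then $G_{g_1+g_2}=G_{g_1}+G_{g_2}$.

\begin{lemma}[Exterior data as absorption]\label{lem:absorption}
Let $f\in C^\infty(\R^n)$ and $\Lambda,\theta,m_1>0$, and put $Z=\overline B_2\times[-\Lambda,\Lambda]$. There are $m\ge m_1$ and $g\in C_c^\infty(\R^n\setminus\overline B_4)$ such that
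\[
\|m^{-1}G_g(x,t)-(t-f(x))\|_{C^k(Z)}<\theta .
\]
\end{lemma}

\begin{proof}
Let $\rho\ge0$ be a fixed nonzero bump function, translated so that its support lies far from the origin, and let $g_1(y)=M\rho(y)\sin(Ny_1)$. As $N\to\infty$, $G_{g_1}$ converges in $C^k(Z)$ to the average
\[
\overline G(x,t)=\frac1{2\pi}\int_{\R^n}\int_0^{2\pi}\big(J(t-M\rho(y)\sin\phi)-J(t)\big)K(x-y)\,d\phi\,dy .
\]
Since $J$ is odd, $\overline G(x,0)=0$. By homogeneity, $M^{2-p}\p_t\overline G(x,t)=A(x,t/M)$, where $A$ is of class $C^k$ and independent of $M$, and
\[
a(x):=A(x,0)=c\int_{\R^n}\rho(y)^{p-2}K(x-y)\,dy,\qquad c>0 .
\]
Hence $M^{2-p}\overline G\to a(x)t$ in $C^k(Z)$ as $M\to\infty$. Also $a/a(0)\to1$ in $C^k(\overline B_2)$ as the support of $\rho$ moves to infinity. We choose first $\rho$, then $M$, then $N$. This gives $m:=a(0)M^{p-2}\ge m_1$ and $\|m^{-1}G_{g_1}-t\|_{C^k(Z)}<\theta/2$.

Now take a ball $W$ whose closure is disjoint from $\overline B_4\cup\supp g_1$. By Lemma~\ref{lem:potentials}, we can approximate $mf$ in $C^k(\overline B_2)$ by a sum $h=\sum c_jK(\cdot-y_j)$ with $y_j\in W$. For the functions $g_N$ in \eqref{eq:bumps} we have $G_{g_N}\to-h$ in $C^k(Z)$. Indeed, derivatives in $x$ fall on $K$, so the proof of Lemma~\ref{lem:bumps} applies to them. Derivatives of order $1\le i\le k$ in $t$ tend to zero by the same computation, since $|J^{(i)}(t-b)-J^{(i)}(t)|\le C(1+|b|^{p-2})$ for $|t|\le\Lambda$. We take $g=g_1+g_N$, with the new parameter $N$ sufficiently large.
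\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:smooth}]
By scaling and approximation, we may assume that $\overline\Omega\subset B_1$ and $f\in C_c^\infty(B_2)$. Let $\Lambda_0=\|f\|_{H^k}+1$, and choose $\Lambda$ such that $\|v\|_{H^k}\le2\Lambda_0$ implies $|v|\le\Lambda$. Fix $\eta\in C_c^\infty(B_2)$ with $\eta=1$ on $B_1$, and $\zeta\in C_c^\infty(B_4;[0,1])$ with $\zeta=1$ on $B_3$. For $0<\mu\le1$, the set
\[
\mathcal H:=\{h\in H^k(\R^n):\ \supp h\subset\overline B_2,\ \|h\|_{H^k}\le\mu\}
\]
is convex and compact in $L^2$. Let $m$ and $g$ be given by Lemma~\ref{lem:absorption}, with $\theta$ and $m_1\ge m_0$ to be chosen. Below, $C$ is independent of $\mu,\theta,m$ and $g$.

For $h\in\mathcal H$, set $v=\mathcal R_m(f+h)$ and $u=\zeta v+g\in C_c^\ell(\R^n)$. By \eqref{eq:separated}, applied in $B_2$,
\[
Lu=Lv+T_v(x,v(x))+G_g(x,v(x))\quad\text{in }B_2,
\]
where
\[
T_v(x,t):=\int_{|y|\ge3}\big(J(t-\zeta(y)v(y))-J(t-v(y))\big)K(x-y)\,dy
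\]
satisfies $\|T_v\|_{C^k(Z)}\le C$. Since $Lv=m(f+h-v)$, we obtain
\begin{equation}\label{eq:residual}
Lu=m\big(h+E_v(x,v(x))\big)\quad\text{in }B_2,
\end{equation}
where $E_v:=m^{-1}(T_v+G_g)-(t-f)$ and $\|E_v\|_{C^k(Z)}\le C/m+\theta$.

Define $\mathcal S(h):=-\eta E_v(\cdot,v)$. As $k>n/2$, the usual estimate for compositions in $H^k$ gives $\|\mathcal S(h)\|_{H^k}\le C(1/m+\theta)$. Thus $\mathcal S$ maps $\mathcal H$ into itself if $\theta$ is small and $m_1$ is large. It is continuous in $L^2$: if $h_j\to h$, then $v_j\to v$ in $L^2$ with bounded $H^k$ norms, hence uniformly. Schauder's theorem provides a fixed point $h$. For this $h$, \eqref{eq:residual} shows that $Lu=0$ in $B_1$.

Finally, we test the equation for $v$ with $v-f$ and use monotonicity:
\[
\|v-f\|_{L^2}^2\le(h,v-f)_{L^2}-m^{-1}\langle Lf,v-f\rangle\le C(\mu+1/m).
\]
Since $\|v-f\|_{H^k}\le3\Lambda_0$ and $\ell<k-n/2$, interpolation gives $\|v-f\|_{C^\ell}<\eps$ if $\mu$ is small and $m_1$ is large. As $u=v$ in $B_3$, the theorem follows.
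\end{proof}

\section{The obstruction at critical points}\label{sec:obstruction}

In this section $p$ is not an even integer. We show that a critical point creates a singularity of $Lu$ which exterior data cannot cancel. For a cutoff function $\psi$, define the distribution $L_\psi v$ by
\[
\langle L_\psi v,\varphi\rangle:=\frac12\int_{\R^{2n}}J(\delta v)\big(\varphi(x)\psi(y)-\varphi(y)\psi(x)\big)\,d\nu .
\]
If $\varphi,\psi\in C_c^\infty$ and $v$ is Lipschitz near their supports, the integral converges absolutely. It is linear in $\psi$, and $L_1=L$. Away from $\supp\psi$,
\[
L_\psi v(x)=\int_{\R^n}J(v(x)-v(y))K(x-y)\psi(y)\,dy .
\]

\begin{lemma}[Noncritical points]\label{lem:noncritical}
Let $v\in C^k(U)$, where $U$ is open and $k\ge2$, and let $\psi\in C_c^\infty(U)$.
\begin{enumerate}[(i)]
\item If $\nabla v\ne0$ on $\supp\psi$, then $L_\psi v\in C^k(U\setminus\supp\psi)$. On a compact subset, its $C^k$ norm is bounded in terms of that subset, $\psi$, $U$, $\|v\|_{C^k(U)}$ and $\min_{\supp\psi}|\nabla v|$.
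\item If $\nabla v(x_0)\neq0$ and $\psi$ is supported sufficiently close to $x_0$, then $L_\psi v$ is of class $C^{k-2}$ near $x_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $a(x,y)=K(x-y)\psi(y)$ and $\Theta(x,t)=\int J(t-v(y))a(x,y)\,dy$. Put $Y=\nabla v/|\nabla v|^2\in C^{k-1}$ and $\mathcal Da=\operatorname{div}_y(Ya)$. Integration by parts gives
\[
\p_t^i\Theta=\int J(t-v)\,\mathcal D^ia\,dy\quad\text{for }i\le k-1 .
\]
One more derivative may fall on $J$. Indeed, $J'$ is locally integrable and $\nabla v\ne0$, so $t\mapsto J'(t-v)$ is continuous and locally bounded with values in $L^1(\supp\psi)$. Derivatives in $x$ fall on $K$. Thus $\Theta\in C^k$ with the stated bounds, and $L_\psi v(x)=\Theta(x,v(x))$.

(ii) Let $X$ be a $C^k$ diffeomorphism from some ball $B_{4\rho}$ onto a neighborhood of $x_0$, with $X(0)=x_0$ and $v(X(\xi))=v(x_0)+\xi_1$. Assume $\supp\psi\subset X(B_\rho)$. For $\xi\in B_\rho$, $0\le r\le2\rho$ and $\omega\in S^{n-1}$, set
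\[
a(\xi,r,\omega):=\Big|\int_0^1DX(\xi-\tau r\omega)\,\omega\,d\tau\Big|^{-n-sp}\big((\psi\circ X)\,|\det DX|\big)(\xi-r\omega).
\]
This function is $C^{k-1}$ in $(\xi,r)$, and $a(\xi,0,\omega)$ is even in $\omega$. In the definition of $L_\psi v$, remove the symmetric set $|X^{-1}(x)-X^{-1}(y)|<\epsilon$, pass to polar coordinates, and let $\epsilon\to0$. Since $J$ is odd, the result is
\[
L_\psi v(X(\xi))=\int_0^{2\rho}r^{p(1-s)-1}\int_{S^{n-1}}J(\omega_1)\,\frac{a(\xi,r,\omega)-a(\xi,0,\omega)}{r}\,d\omega\,dr .
\]
The right-hand side is $C^{k-2}$ in $\xi$.
\end{proof}

The next lemma is where the parity of $p$ enters.

\begin{lemma}\label{lem:fourier}
There are constants $c_j$, with $c_0=-2i\Gamma(p)\sin(\pi p/2)\ne0$, such that the following holds. If $M\in\N$, $R\ge1$, and $a\in C^M(\R)$ is supported in a subinterval of $[-R,R]$ of length at most $1$, then for $\tau\ge1$
\[
\Big|\int_\R e^{-i\tau r}J(r)a(r)\,dr-\sum_{j<M}c_j\,a^{(j)}(0)\,\tau^{-p-j}\Big|\le C_MR^{p-1}\|a\|_{C^M}\,\tau^{-M}.
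\]
\end{lemma}

\begin{proof}
Fix $\zeta\in C_c^\infty(-1,1)$ equal to $1$ near $0$. Write $a=\zeta P+b$, where $P$ is the Taylor polynomial of $a$ at $0$ of degree $M-1$. Then $\|(Jb)^{(M)}\|_{L^1}\le CR^{p-1}\|a\|_{C^M}$, which gives the error term. As $\tau\to\infty$, the Fourier transform of $\zeta r^jJ(r)$ differs by a rapidly decreasing function from that of the homogeneous distribution $r^jJ(r)$. For $\tau>0$ the latter is a multiple of $\tau^{-p-j}$, and for $j=0$ it equals $-2i\Gamma(p)\sin(\pi p/2)\tau^{-p}$; see \cite[Section~7.1]{Hor90}.
\end{proof}

Fix $\chi\in C_c^\infty(B_2)$ with $\chi=1$ on $B_1$. The following two lemmas contradict each other at a saddle point.

\begin{lemma}[Blow-up at a critical point]\label{lem:blowup}
Let $k\ge2$ and $k>\gamma:=2p-2-sp$. Suppose that $u$ is $(s,p)$-harmonic and of class $C^k$ near $0$, that $\nabla u(0)=0$, and that $Q(x):=\frac12x\cdot D^2u(0)x$ is nondegenerate. Then $L_\chi Q\in C^\infty(B_{1/2})$.
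\end{lemma}

\begin{proof}
Assume $u(0)=0$ and set $u_r(x)=r^{-2}u(rx)$. Then $u_r\to Q$ in $C^k(\overline B_5)$ as $r\to0$. Let $\psi(y)=\chi(y/2)-\chi(y)$, which is supported in $\{1\le|y|\le4\}$. After replacing $u$ by some $u_{r_0}$, we may assume that for $0<r\le1$ the functions $u_r$ are $(s,p)$-harmonic in $B_5$, bounded in $C^k(B_5)$, and satisfy $|\nabla u_r|\ge c>0$ on $\supp\psi$. By Lemma~\ref{lem:noncritical}(i),
\begin{equation}\label{eq:shell}
\|L_\psi u_r\|_{C^k(B_{1/2})}\le C\quad\text{for }0<r\le1 .
\end{equation}
Define
\[
F(x,t):=\int J(t-u(y))K(x-y)(1-\chi(y))\,dy .
\]
For $r=2^{-l}$ we have $1=\chi+\sum_{j=0}^{l-1}\psi(2^{-j}\cdot)+(1-\chi(r\,\cdot))$. By scaling, the equation $Lu_r=0$ becomes
\begin{equation}\label{eq:dyadic}
L_\chi u_r+\sum_{j=0}^{l-1}2^{j\gamma}(L_\psi u_{2^jr})(2^{-j}x)+r^{-\gamma}F(rx,u(rx))=0\quad\text{in }B_{1/2}.
\end{equation}

Let $d$ be the largest integer less than $p-1$. The derivative $J^{(d)}$ is H\"older continuous on all of $\R$ with exponent $p-1-d\in(0,1]$. Taylor's formula therefore gives
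\[
F(x,t)=\sum_{i=0}^dF_i(x)t^i+O(|t|^{p-1}),
\]
where the $F_i$ are smooth on $\overline B_{1/2}$ by the integrability of $u$ at infinity. Since $u(x)=O(|x|^2)$, the function $F(x,u(x))$ is the sum of a $C^k$ function and an error $O(|x|^{2p-2})$.

Now test \eqref{eq:dyadic} with $\p^\alpha\varphi$, where $|\alpha|=k$ and $\varphi\in C_c^\infty(B_{1/2})$, and let $l\to\infty$. The last term contributes $O(r^{k-\gamma}+r^{sp})\to0$. By \eqref{eq:shell}, the $j$-th summand contributes $O(2^{j(\gamma-k)})$, uniformly in $l$. Moreover, $L_\psi u_{2^jr}\to L_\psi Q$ uniformly on $B_{1/2}$ for fixed $j$, and $L_\chi u_r\to L_\chi Q$ as distributions. Hence
\[
\p^\alpha L_\chi Q=-\sum_{j=0}^\infty2^{j(\gamma-k)}(\p^\alpha L_\psi Q)(2^{-j}x)\quad\text{in }B_{1/2}.
\]
By Lemma~\ref{lem:noncritical}(i), $L_\psi Q$ is smooth on $\overline B_{1/2}$, so the series converges with all its derivatives. Thus all derivatives of order $k$ of $L_\chi Q$ are smooth.
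\end{proof}

\begin{lemma}[Singularity on the null cone]\label{lem:cone}
If $n\ge2$ and $Q$ is a nondegenerate indefinite quadratic form, then $L_\chi Q\notin C^\infty(B_{1/2})$.
\end{lemma}

\begin{proof}
Choose $x_0\in B_{1/2}\setminus\{0\}$ with $Q(x_0)=0$. Then $\nabla Q(x_0)\ne0$. Write $\chi=\psi_0+\psi_1+\psi_2$, where $\psi_0$ and $\psi_1$ are supported in small disjoint neighborhoods of $x_0$ and $0$ and equal $1$ near these points, respectively. By Lemma~\ref{lem:noncritical}, $L_{\psi_0}Q$ and $L_{\psi_2}Q$ are smooth near $x_0$. It suffices to show that the continuous function $L_{\psi_1}Q$ is not.

Let $X(t)$ be a smooth curve with $X(0)=x_0$ and $Q(X(t))=t$. Let $\theta\in C_c^\infty(\R)$ have arbitrarily small support and $\theta(0)=1$. The function $T(t):=\theta(t)L_{\psi_1}Q(X(t))$ has Fourier transform
\[
\widehat T(\tau)=\int_{\R^n}e^{-i\tau Q(y)}\int_\R e^{-i\tau r}J(r)\,a(r,y)\,dr\,dy,
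\]
where
\[
a(r,y):=\theta(r+Q(y))\,K\big(X(r+Q(y))-y\big)\,\psi_1(y)
\]
is smooth and compactly supported. Apply Lemma~\ref{lem:fourier} in $r$, with $M>p+n/2+1$. Then apply the method of stationary phase \cite[Section~7.7]{Hor90} in $y$ to each term of the expansion. As $a(0,0)=K(x_0)$, this gives
\[
\widehat T(\tau)=c_0\,c_Q\,K(x_0)\,\tau^{-p-n/2}+O(\tau^{-p-n/2-1}),\qquad c_Q\neq0 .
\]
So $\widehat T$ is not rapidly decreasing, and $T$ is not smooth.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:obstruction}]
Part (i) follows from Lemmas~\ref{lem:blowup} and \ref{lem:cone} after a translation.

For (ii), suppose that $u(x_0)=u(y_0)=0$, $u'(x_0)\ne0$ and $u'(y_0)=0$, where $x_0,y_0\in\Omega$. Take $0\le\psi\le1$ supported close to $x_0$, equal to $1$ near $x_0$ and to $0$ near $y_0$. Let $X$ be the local inverse of $u$ at $x_0$, and let $\theta\ge0$ be a cutoff function with small support and $\theta(0)=1$. By Lemma~\ref{lem:noncritical}(ii), $L_{1-\psi}u=-L_\psi u$ is $C^{k-2}$ near $x_0$. Hence
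\[
T(t):=\int_\R J(t-u(y))\,b(t,y)\,dy,\qquad b(t,y):=\theta(t)K(X(t)-y)(1-\psi(y)),
\]
belongs to $C_c^{k-2}(\R)$. Since $k-2\ge p+1$, we have $\widehat T(\tau)=O(\tau^{-p-1})$.

Note that $\|b(\cdot,y)\|_{C^k}\le C(1+|y|)^{-1-sp}$. Apply Lemma~\ref{lem:fourier} to $r\mapsto b(r+u(y),y)$, with $M=k$ and $R=1+|u(y)|$. The errors are integrable in $y$, and we get
\[
\widehat T(\tau)=c_0\,\tau^{-p}\,\widehat\mu(\tau)+O(\tau^{-p-1}),
\]
where $\mu$ is the image under $u$ of the finite positive measure $b(u(y),y)\,dy$. It follows that $\widehat\mu(\tau)=O(1/|\tau|)$, so $\mu$ has a density in $L^2(\R)$. By the Cauchy--Schwarz inequality, $\mu([-\epsilon,\epsilon])=o(\epsilon^{1/2})$. On the other hand, $|u(y)|\le C|y-y_0|^2$ near $y_0$ and $b(0,y_0)>0$. Therefore $\mu([-\epsilon,\epsilon])\ge c\,\epsilon^{1/2}$, a contradiction.
\end{proof}

\section{Proofs of Propositions~\ref{prop:density}, \ref{prop:dichotomy} and \ref{prop:control}}\label{sec:consequences}

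\begin{proof}[Proof of Proposition~\ref{prop:density}]
If $f\in C_c^\infty(\Omega)$, then $u_{f+g}=u_g$. So Theorem~\ref{thm:runge} shows that the closure of the set in (i) contains $C_c^\infty(\Omega)$, which is dense in $V$.

For (ii), take a ball $B\supset\overline\Omega$ and approximate $f$ uniformly on $\overline\Omega$ by a function in $C_c^\infty(B)$. Then apply Theorem~\ref{thm:runge} with $B$ in place of $\Omega$ and any ball $W$ outside $\overline B$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:dichotomy}]
For $p=2$, density is \cite[Theorem~1.1]{DSV17}, applied in a slightly larger ball. For the other even integers it is Theorem~\ref{thm:smooth}.

Suppose that $p$ is not an even integer, and let $k$ be as in Theorem~\ref{thm:obstruction}. If $n\ge2$, let $f$ be a nondegenerate indefinite quadratic form. Every function sufficiently close to $f$ in $C^2(\overline B_1)$ has a critical point near $0$ with invertible and indefinite Hessian. If $n=1$, let $f(x)=(3x)^3-9x$. It has a nondegenerate critical point at $-1/3$, and it takes the same value at the noncritical point $2/3$. This configuration also persists under small $C^2$ perturbations. In both cases, Theorem~\ref{thm:obstruction} shows that a neighborhood of $f$ in $C^k(\overline B_1)$ contains no $(s,p)$-harmonic function.
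\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:control}]
Let $Y=V\cap L^2(\Omega)$. The operator $w\mapsto L(w+g(t))$ from $Y$ to $Y^*$ is continuous and monotone, has growth $p-1$, and is coercive with respect to $[\,\cdot\,]$. By the theory of monotone evolution equations \cite[Chapter~2, Section~1]{Lio69}, problem \eqref{eq:parabolic} has a unique solution with
\[
u-g\in L^p(0,T;Y)\cap C([0,T];L^2(\Omega)),\qquad\p_t(u-g)\in L^{p'}(0,T;Y^*),
\]
and the energy identity holds in this class.

Choose a finite sum $\tilde f=\sum_ia_i(t)\varphi_i(x)$, with $a_i$ smooth and $\varphi_i\in C_c^\infty(\Omega)$, such that $\sup_t\|f(t)-\tilde f(t)\|_{L^2}<\eps/4$. Put $\Phi=\tilde f+g$, $w=u-\Phi$ and $R=\p_t\tilde f+L\Phi$. Then
\[
\frac12\frac d{dt}\|w\|_{L^2}^2+\langle L(\Phi+w)-L\Phi,w\rangle=-\langle R,w\rangle\le C\|R\|_*[w].
\]
Lemma~\ref{lem:coercive} with $\kappa=0$ and Young's inequality give
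\[
\sup_t\|w(t)\|_{L^2}^2\le(\eps/4)^2+CT\lambda^p+C_\lambda\int_0^T\|R(t)\|_*^{p'}\,dt,
\]
with constants independent of $g$. We fix $\lambda$ with $CT\lambda^p<(\eps/4)^2$. It remains to make the integral arbitrarily small.

Let $\eta>0$. By Lemma~\ref{lem:truncation}, there is $h\in C([0,T]\times\overline\Omega)$ with
\[
\|\p_t\tilde f(t)+L\tilde f(t)-h(t)\|_*\le\eta\quad\text{for all }t.
\]
Divide $[0,T]$ into finitely many intervals $I_i$ on which $|h(t)-h(t_i)|\le\eta$, where $t_i\in I_i$. Lemma~\ref{lem:bumps} gives $g_i\in C_c^\infty(W)$ such that
\[
|L(\tilde f(t)+g_i)-L\tilde f(t)+h(t_i)|\le\eta\quad\text{in }\Omega,\text{ for all }t.
\]
Set $g=\sum_i\theta_i(t)g_i$, where $0\le\theta_i\le1$ is smooth and compactly supported in the interior of $I_i$. At times when some $\theta_i(t)=1$, we have $\|R(t)\|_*\le C\eta$. At all other times, \eqref{eq:separated} bounds $\|R(t)\|_*$ by a constant independent of the choice of the $\theta_i$, and we can make the set of these times as small in measure as we wish. Thus we can achieve $\int_0^T\|R\|_*^{p'}\,dt\le CT\eta^{p'}$, which completes the proof.
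\end{proof}

\begin{thebibliography}{DKP16}

\bibitem[CDV19]{CDV19} A.~Carbotti, S.~Dipierro and E.~Valdinoci. \emph{Local Density of Solutions to Fractional Equations}. De Gruyter, 2019.

\bibitem[DKP16]{DKP16} A.~Di Castro, T.~Kuusi and G.~Palatucci. Local behavior of fractional $p$-minimizers. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire}, 33:1279--1299, 2016.

\bibitem[DPV12]{DPV12} E.~Di Nezza, G.~Palatucci and E.~Valdinoci. Hitchhiker's guide to the fractional Sobolev spaces. \emph{Bull. Sci. Math.}, 136:521--573, 2012.

\bibitem[DSV17]{DSV17} S.~Dipierro, O.~Savin and E.~Valdinoci. All functions are locally $s$-harmonic up to a small error. \emph{J. Eur. Math. Soc.}, 19:957--966, 2017.

\bibitem[DSV19]{DSV19} S.~Dipierro, O.~Savin and E.~Valdinoci. Local approximation of arbitrary functions by solutions of nonlocal equations. \emph{J. Geom. Anal.}, 29:1428--1455, 2019.

\bibitem[GSU20]{GSU20} T.~Ghosh, M.~Salo and G.~Uhlmann. The Calder\'on problem for the fractional Schr\"odinger equation. \emph{Anal. PDE}, 13:455--475, 2020.

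\bibitem[Gru26]{Gru26} F.~Grube. A strong-type unique continuation principle for the fractional $p$-Laplacian. arXiv:2604.18571, 2026.

\bibitem[H\"or90]{Hor90} L.~H\"ormander. \emph{The Analysis of Linear Partial Differential Operators I}. Springer, second edition, 1990.

\bibitem[KLZ22]{KLZ22} M.~Kar, Y.-H.~Lin and P.~Zimmermann. Determining coefficients for a fractional $p$-Laplace equation from exterior measurements. arXiv preprint, December 2022.

\bibitem[KS80]{KS80} D.~Kinderlehrer and G.~Stampacchia. \emph{An Introduction to Variational Inequalities and Their Applications}. Academic Press, 1980.

\bibitem[KN67]{KN67} J.~J.~Kohn and L.~Nirenberg. Degenerate elliptic-parabolic equations of second order. \emph{Comm. Pure Appl. Math.}, 20:797--872, 1967.

\bibitem[KV84]{KV84} R.~Kohn and M.~Vogelius. Determining conductivity by boundary measurements. \emph{Comm. Pure Appl. Math.}, 37:289--298, 1984.

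\bibitem[Kry18]{Kry18} N.~V.~Krylov. On the paper ``All functions are locally $s$-harmonic up to a small error'' by Dipierro, Savin, and Valdinoci. arXiv:1810.07648, 2018.

\bibitem[Lio69]{Lio69} J.-L.~Lions. \emph{Quelques m\'ethodes de r\'esolution des probl\`emes aux limites non lin\'eaires}. Dunod, 1969.

\bibitem[Rie38]{Rie38} M.~Riesz. Int\'egrales de Riemann--Liouville et potentiels. \emph{Acta Sci. Math. (Szeged)}, 9:1--42, 1938.

\bibitem[RS20]{RS20} A.~R\"uland and M.~Salo. Quantitative approximation properties for the fractional heat equation. \emph{Math. Control Relat. Fields}, 10:1--26, 2020.

\bibitem[VM19]{VM19} J.~Villa-Morales. The set of $p$-harmonic functions in $B_1$ is total in $C^k(\bar B_1)$. arXiv:1906.00268, 2019.

\bibitem[War19]{War19} M.~Warma. Approximate controllability from the exterior of space-time fractional diffusive equations. \emph{SIAM J. Control Optim.}, 57:2037--2063, 2019.

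\end{thebibliography}

\end{document}
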